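\documentclass[12pt]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\oh}{\tfrac12}
\newcommand{\bH}{\mathsf{H}}
\newcommand{\bK}{\mathsf{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}

\begin{document}

\title{Height fluctuations of lozenge tilings in an ergodic columnar medium,
with application to a quasiperiodic roughening transition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider random lozenge tilings whose weights are constant along columns
and form an arbitrary bounded ergodic sequence across them. The surface has
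no tilt along the columns, and its other slope is set by a Fermi level $E$.
We show that its fluctuations are decided by the Lyapunov exponent
$\gamma(E)$ of a Jacobi matrix. For almost every $E$ with $\gamma(E)=0$ the
height function converges to the Gaussian free field, with the same coupling
constant as for uniform weights. For every $E$ with $\gamma(E)>0$ its
fluctuations are bounded. In particular, weights of Aubry--Andr\'e type produce
a roughening transition at coupling $\lambda=1$, for every irrational
frequency. Finally, for arbitrary bounded columnar weights the variance at
distance $L$ is $O(\sqrt L)$, and this order is attained.
\end{abstract}

\section{Introduction}

\subsection{Tilings in a columnar medium}

\subsubsection{}

A lozenge tiling can be viewed as a family of nonintersecting paths, or as a
stepped surface with height function $h(t,x)$. For doubly periodic weights, a
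surface which is not frozen is either smooth, with bounded variance, or rough,
with logarithmic variance \cite{KOS}. The continuum object associated with the
rough phase is the Gaussian free field \cite{Ke}.

In this paper the weights do not depend on $t$ and need not be periodic in
$x$. Physically, the paths are flux lines among columnar defects \cite{NV}.
The transfer matrix of one path is a Jacobi matrix $H$ and, up to an additive
constant, every bounded Jacobi matrix with off-diagonal entries bounded away
from zero arises in this way. Filling the spectrum of $H$ above a level $E$
gives a Gibbs measure in which the paths run, on average, parallel to the
columns; see Definition \ref{defG}.

\subsubsection{}

The problem we address is to decide in which media the free field survives.
For weak modulations there is a heuristic answer, the Harris--Luck criterion
\cite{L}. For the quasiperiodic Ising model it was confirmed by Gallone and
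Mastropietro \cite{GM}, who use the renormalization group and assume small
coupling and Diophantine frequencies. They note that different behavior is
expected without such assumptions. They also note that the asymptotics of
fermionic correlations had not been derived directly from the quasiperiodic
Schr\"odinger equation. Fermi levels in the gaps were treated, again at small
coupling, in \cite{BGM}.

For dimers on the square lattice with independent layers, Moulard and
Toninelli \cite{MT} expressed the free energy through a Lyapunov exponent and
found its singularities. Among their open problems is the nature of the phases
in which one of the slopes is locked, and our measures are analogs of those
phases. A different layered environment is studied in \cite{BPZ}, and a general
free field criterion for paths with convergent recurrence coefficients is given
in \cite{D}. To our knowledge, the threshold at which a quasiperiodic medium
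destroys the free field has not been located in any dimer model.

\subsection{Roughening}

\subsubsection{}

Let the medium be stationary and ergodic, and let $\gamma(E)$ be the Lyapunov
exponent of $H$. Our main result, Theorem \ref{t2}, is a dichotomy. For almost
every $E$ with $\gamma(E)=0$, and almost every realization of the medium, the
centered height function converges to the Gaussian field with covariance
$$
-\frac1{2\pi^2}\,\log\big|v(\tau-\tau')+i(\xi-\xi')\big|\,,
$$
where $v>0$ is nonrandom. For every $E$ with $\gamma(E)>0$ the centered height
differences are tight. The theorem has no smallness, smoothness, mixing, or
arithmetic hypothesis.

\subsubsection{}

In Section \ref{secAA} we choose the weights so that $H$ is, up to a constant,
the almost Mathieu operator with potential $2\lambda\cos2\pi(\theta+x\alpha)$.
For every irrational $\alpha$, almost every density of paths, and almost every
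$\theta$, we obtain
$$
\Var\big(h(t,0)-h(0,0)\big)=
\begin{cases}
(\pi^{-2}+o(1))\log t\,, & \lambda<1\,,\\
O(1)\,, & \lambda>1\,.
\end{cases}
$$
Thus the transition of Aubry and Andr\'e \cite{AA} is also a roughening
transition of a classical random surface; see Corollary \ref{corAA}.

\subsubsection{}

We start from the fermionic formula for correlations of interlacing
configurations, in the form given in \cite{OR}. In an aperiodic medium the
resulting kernel has no contour integral representation suited to steepest
descent. It turns out to be enough to know that the squares of the solutions of
$Hu=Eu$ have mean values; see Theorem \ref{t1}.

The existence of these mean values comes from the theory of Kotani \cite{Ko}
and Deift and Simon \cite{DS}. Avila, Last, and Simon \cite{ALS} proved it and
used it to obtain the sine kernel, in the energy variable, for the zeros of
orthogonal polynomials. That paper is the closest to ours in technique, and the
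idea of perturbing solutions at energy scale $1/L$ is taken from it. Our use of
cumulants follows \cite{So}, and the cancellation of the higher ones follows
\cite{Ke}.

In the smooth phase, bounded fluctuations at equal times are familiar when the
Fermi projection is exponentially localized, see for example \cite{PS}. We do
not assume localization.

\subsection{Universality and its limits}

In the rough phase the medium affects only the velocity $v$, and not the
coupling constant. Boundedness of the weights alone is far from implying this.
Theorem \ref{t3} shows that with bounded columnar weights the variance at
distance $L$ can be of order $\sqrt L$, and cannot be larger.

Three cases lie outside Theorem \ref{t2} and Corollary \ref{corAA}: surfaces
tilted along the columns, a Lebesgue null set of levels with $\gamma(E)=0$, and
the critical coupling $\lambda=1$.

\section{The path process}

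\subsection{Configurations}

\subsubsection{}

A \emph{medium} is a pair of sequences
$$
a_x,\,b_x\in[\kappa^{-1},\kappa]\,,\qquad x\in\Z\,,
$$
where $\kappa$ is a constant. A path takes values in $\Z$ at integer times and
in $\Z+\oh$ at half-integer times, and moves by $\pm\oh$ at each step. A step
between $x$ and $x+\oh$, in either direction, has weight $a_x$. A step between
$x+\oh$ and $x+1$ has weight $b_x$. A configuration is a family of paths which
never meet. Its two kinds of steps and its vacant sites are the three kinds of
lozenges of a tiling.

For $t,x\in\Z$ let $\eta(t,x)$ be the indicator that a path visits $(t,x)$. The
height function $h$ increases by one across each path, so that
$$
h(t,x)-h(t,x-1)=\eta(t,x)\,.
$$
It is defined up to one additive constant, and its differences are local
functions of the configuration.

\subsubsection{}\label{conv}

Set $(A\psi)(x+\oh)=a_x\psi(x)+b_x\psi(x+1)$. The transfer matrix of one path
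over a unit of time is $H=A^*A\ge0$, that is,
\begin{gather*}
(H\psi)(x)=c_x\psi(x+1)+d_x\psi(x)+c_{x-1}\psi(x-1)\,,\\
c_x=a_xb_x\,,\qquad d_x=a_x^2+b_{x-1}^2\,.
\end{gather*}
Conversely, let $c,d$ be bounded, with $\inf c>0$ and $\inf d\ge3\sup c$. The
maps $y\mapsto d_x-c_{x-1}^2/y$ are uniform contractions of
$[2\sup c,\,\sup d]$. Hence
\begin{equation}\label{cf}
a_x^2=d_x-\frac{c_{x-1}^2}{a_{x-1}^2}\,,\qquad b_x=\frac{c_x}{a_x}
\end{equation}
has a unique solution with all $a_x^2$ in this interval, and it is a medium.

\subsection{Probabilities}

\subsubsection{}

Fix $E>0$ which is not an eigenvalue of $H$ on $\ell^2(\Z)$, and put
$$
P=\one_{(E,\infty)}(H)\,,\qquad Q=1-P\,.
$$
First confine the paths to the strip $|x|\le n$ at integer times. This replaces
$H$ by its truncation $H_n$, which is positive definite with simple spectrum.
Let $r$ be the number of its eigenvalues above $E$. Take $r$ paths, periodic in
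time, with probability proportional to the product of the weights, and let the
period tend to infinity. In the strip we take $h(t,x)$ to be the number of
paths at positions $\le x$.

The weight of a half-step of the whole configuration is a minor of $A$. The
transfer matrix is therefore $\Lambda^rH_n$. Its top eigenvalue is simple, and
the top eigenvector is the wedge product of the eigenvectors of $H_n$ above $E$.
The variable $\eta(t,x)$ is represented by the creation operator of
$H_n^{-t}\delta_x$ times the annihilation operator of $H_n^{t}\delta_x$. For
$t_1\le\dots\le t_m$, Wick's formula \cite[Lemma 1]{OR} gives
\begin{gather}
\Big\langle\prod_{i=1}^m\eta(t_i,x_i)\Big\rangle=\det\big(K_{ij}(x_i,x_j)\big)\,,
\label{det}\\
K_{ij}=
\begin{cases}
(H/E)^{t_i-t_j}\,P\,, & i\le j\,,\\
-(H/E)^{t_i-t_j}\,Q\,, & i>j\,,
\end{cases}\notag
\end{gather}
with $H_n$ in place of $H$. The points are allowed to coincide. The powers of
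$E$ cancel in the determinant; they are inserted so that $\|K_{ij}\|\le1$.

\subsubsection{}

A prescribed step is also selected by one creation and one annihilation
operator. So the probability of any local event is a polynomial, independent of
$n$ for large $n$, in finitely many matrix elements of
$H_n^k\,\one_{(E,\infty)}(H_n)$, $k\in\Z$. These converge as $n\to\infty$,
because the spectral measures of $H_n$ converge weakly to those of $H$, which
have no atom at $E$.

\begin{definition}\label{defG}
The Gibbs measure with \emph{Fermi level} $E$ is the limit of the strip
measures as $n\to\infty$.
\end{definition}

This measure is invariant under shifts of $t$ and satisfies \eqref{det}. The
symbols $\langle\,\cdot\,\rangle$ and $\Var$ always refer to a fixed medium.
Averages over a random medium are denoted by $\EE$.

\subsection{Cumulants and variances}

\subsubsection{}

For a finitely supported real function $F$, put
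$\eta_t(F)=\sum_xF(x)\eta(t,x)$, and regard $F$ also as a multiplication
operator. By \eqref{det}, the joint cumulant of
$\eta_{t_1}(F_1),\dots,\eta_{t_m}(F_m)$ equals
\begin{equation}\label{cum}
(-1)^{m-1}\sum_\sigma
\tr\big(F_1\,K_{1,\sigma(1)}\,F_{\sigma(1)}\,K_{\sigma(1),\sigma^2(1)}\cdots
K_{\sigma^{m-1}(1),1}\big)\,,
\end{equation}
where $\sigma$ runs over the $m$-cycles. For $m\ge2$ every cycle has an ascent
and a descent, so each product contains a factor $PF_iQ$ and another factor
$QF_jP$. Consequently the absolute value of \eqref{cum} is at most
\begin{equation}\label{cumb}
(m-1)!\;\max_j\|QF_jP\|_2^2\;\max_j\|F_j\|^{m-2}\,,
\end{equation}
where $\|\cdot\|_2$ is the Hilbert--Schmidt norm.

\subsubsection{}

Let $\cH$ be the Hilbert space of Hilbert--Schmidt operators $X$ with $X=QXP$.
It carries the commuting self-adjoint operators
$$
E_-X=HX\,,\qquad E_+X=XH\,,\qquad D=E_+-E_-\,,\qquad q=E_-/E_+\,.
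$$
We have $0\le E_-\le E\le E_+\le\|H\|$, the operator $D$ has no kernel, and
\begin{equation}\label{qD}
D/\|H\|\le1-q\le D/E\,.
\end{equation}
Note that $D(QFP)=Q[F,H]P$. The case $m=2$ of \eqref{cum} reads
\begin{equation}\label{var}
\Var\sum_t\eta_t(F_t)=\sum_{t,s}\big(X_t,\,q^{|t-s|}X_s\big)\,,
\qquad X_t=QF_tP\,.
\end{equation}

\subsubsection{}

Let $\chi_x$ be the indicator of $(-\infty,x]$. The operator $Q\chi_xP$ need not
belong to $\cH$, but
$$
Y_x=Q\,[\chi_x,H]\,P
$$
does, since $[\chi_x,H]$ has only two nonzero entries, $\pm c_x$. Let $\nu_x$ be
the joint spectral measure of $(E_-,E_+)$ for the vector $Y_x$. If $\mu_{x,y}$
are the spectral measures of $H$ for the pairs $\delta_x,\delta_y$, then $\nu_x$
is the restriction to $\{E_-\le E<E_+\}$ of
\begin{equation}\label{nu}
c_x^2\big(\mu_{x,x}\otimes\mu_{x+1,x+1}+\mu_{x+1,x+1}\otimes\mu_{x,x}
-2\,\mu_{x,x+1}\otimes\mu_{x,x+1}\big)\,.
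\end{equation}

\begin{lemma}\label{l1}
In any medium, and also in any strip, $\nu_x(D\le\ep)\le2\ep^2$.
\end{lemma}

\begin{proof}
Let $\Pi=\one_{[E-\ep,E+\ep]}(H)$. The left-hand side is at most the squared
Hilbert--Schmidt norm of
$$
\Pi\,[\chi_x,H]\,\Pi=\big[\Pi(\chi_x-\oh)\Pi\,,\,(H-E)\Pi\big]\,.
$$
The first expression has rank at most $2$, and the second has norm at most
$\ep$.
\end{proof}

Dyadic summation gives
\begin{equation}\label{dyad}
\begin{gathered}
\int_{D\le\ep}\frac{d\nu_x}{D}\le C\ep\,,\qquad
\int_{D>\ep}\frac{d\nu_x}{D^3}\le\frac C\ep\,,\\
\int_{D>\ep}\frac{d\nu_x}{D^2}\le C\log(2+\ep^{-1})\,.
\end{gathered}
\end{equation}
By the triangle inequality, Lemma \ref{l1} and \eqref{dyad} also hold for the
spectral measure of any convex combination of the vectors $Y_x$.

\subsubsection{}

Increments of $h$ in the direction of the columns are not covered by
\eqref{var}. For a finitely supported real sequence $m_t$ put
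$$
S_m(q)=\sum_{t,s}m_tm_s\,q^{|t-s|}\ge0\,.
$$

\begin{lemma}\label{l2}
Let $\sum m_t=0$, let $\beta_x$ be a finitely supported probability vector, and
let $Y=\sum\beta_xY_x$. Then
$$
\Var\sum_{t,x}m_t\,\beta_x\,h(t,x)=\big(Y,\,S_m(q)\,D^{-2}\,Y\big)\,,
$$
where the right-hand side is understood as a spectral integral.
\end{lemma}

\begin{proof}
In a strip this is \eqref{var} with $F_t=m_t\sum\beta_x\chi_x$. Since
$S_m(1)=0$, we have $S_m(q)D^{-2}\le C/D$. By \eqref{dyad}, the region
$D\le\ep$ contributes $O(\ep)$, uniformly in $n$ and also in the plane. After a
continuous cutoff of this region, the integrand, extended by zero outside
$\{E_-\le E<E_+\}$, is bounded and continuous off the lines $E_\pm=E$. The
measure is a fixed finite combination of products of spectral measures of $H_n$.
It converges weakly, and its limit does not charge these lines.
\end{proof}

In particular, for $t\ge1$,
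\begin{equation}\label{col}
\Var\big(h(t,x)-h(0,x)\big)=2\int\frac{1-q^t}{D^2}\,d\nu_x
=2\int_{D>1/t}\frac{d\nu_x}{D^2}+O(1)\,.
\end{equation}
The second equality follows from \eqref{dyad} and the bounds $1-q^t\le CtD$ and
$q^t\le C/(tD)$.

We shall also use the following consequence of \eqref{qD}. If $|m_t|\le C/L$ and
$m_t=0$ for $|t|>CL$, then
\begin{equation}\label{Sb}
S_m(q)\le C'\min\Big(1,\frac1{LD}\Big)\,,\qquad\text{and}\qquad
S_m(q)\le C'LD\quad\text{if }\sum m_t=0\,.
\end{equation}

\section{Asymptotics}

\subsection{The rough phase}

\subsubsection{}

For real $\phi\in C_c^\infty(\R^2)$ with $\iint\phi=0$, and real $L\to\infty$,
we study
$$
h_L(\phi)=\iint\phi(\tau,\xi)\,\big(h-\langle h\rangle\big)
(\lfloor L\tau\rfloor,\lfloor L\xi\rfloor)\,d\tau\,d\xi\,.
$$
In this subsection the medium is deterministic, and we assume only that $E$ has
the following property.

\begin{definition}
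The level $E$ is \emph{regular} if, for every real solution of $Hf=Ef$, the
averages $\frac1n\sum_{x=1}^nf(x)^2$ and $\frac1n\sum_{x=1}^nf(-x)^2$ have a
common finite limit.
\end{definition}

This limit is a quadratic form on the two-dimensional space of solutions. It is
positive definite, by the Cauchy--Schwarz inequality applied to the average of
the constant Wronskian. In particular, $E$ is not an eigenvalue. Let $f_1,f_2$
be an orthonormal basis and $u=(f_1+if_2)/\sqrt2$. Then
\begin{equation}\label{mean}
\frac1L\sum_x|u(x)|^2\,\delta_{x/L}\to d\xi\,,\qquad
\frac1L\sum_xu(x)^2\,\delta_{x/L}\to0
\end{equation}
vaguely, and the distribution functions converge locally uniformly. The number
$$
w=2c_x\,\Im\big(u(x+1)\,\bar u(x)\big)
$$
is nonzero and independent of $x$. Replacing $u$ by $\bar u$ if necessary, we
assume $w>0$, and we set $v=w/E$.

\subsubsection{}

Fix $z$ with $\Im z>0$ and let $H\psi=(E+z/L)\psi$. Define $Z_x=(Z^+_x,Z^-_x)$ by
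$$
\psi(y)=Z_x^+\,u(y)+Z_x^-\,\bar u(y)\,,\qquad y=x,\,x+1\,.
$$
Variation of constants gives
$$
Z_x=Z_{x-1}+\frac{z}{iwL}\,M_xZ_{x-1}\,,\qquad
M_x=\begin{pmatrix}|u(x)|^2&\bar u(x)^2\\-u(x)^2&-|u(x)|^2\end{pmatrix}.
$$
We claim that, for each fixed $R$,
\begin{equation}\label{avg}
Z_x^\pm=Z_0^\pm\,e^{\mp izx/(wL)}+o(1)\,|Z_0|\,,\qquad|x|\le RL\,,
\end{equation}
uniformly. Indeed, by \eqref{mean} the mean of $M_x$ is
$\operatorname{diag}(1,-1)$. Summation by parts shows that the exponentials in
\eqref{avg} satisfy the summed recursion up to a uniform error $o(1)|Z_0|$.
Since $L^{-1}\sum_{|x|\le RL}\|M_x\|$ is bounded, Gronwall's inequality gives
\eqref{avg} for $x\ge0$. As $M_x^2=0$, the backward recursion has the same form,
with the opposite sign, and this gives the claim for $x<0$.

\subsubsection{}

Let $\psi_\pm$ be the solutions which are square summable at $\pm\infty$. The
current \eqref{cur} of a solution equals $\frac w2(|Z_x^+|^2-|Z_x^-|^2)$. For
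$\psi_+$ it is negative, so $|Z^+_x|\le|Z_x^-|$ for all $x$. Normalize
$Z_0^-=1$. Applying \eqref{avg} at $x=\lfloor RL\rfloor$, we get
$$
\limsup_{L\to\infty}|Z_0^+|\le e^{-2R\,\Im z/w}
$$
for every $R$, so $Z_0^+\to0$. In the same way, $\psi_-$ can be normalized so
that $Z_0\to(1,0)$. The Wronskian in \eqref{green} then tends to $-iw$, and the
Green function satisfies
\begin{equation}\label{res}
G(x,y;E+z/L)=\frac iw\,u(x)\,\bar u(y)\,e^{iz(y-x)/(wL)}+o(1)\,|u(x)u(y)|\,,
\end{equation}
uniformly for $-RL\le x\le y\le RL$.

\subsubsection{}

Put $\bH=L(H-E)$ and let $\one_R$ be the indicator of $|x|\le RL$. By
\eqref{res} and \eqref{mean},
$$
\tr\one_R\,(\bH-z)^{-1}\to2Ri/w\,,\qquad\Im z>0\,.
$$
By the continuity theorem recalled in Section \ref{herg}, it follows that
\begin{equation}\label{trace}
\|\one_R\,g(\bH)\|_2^2\to\frac{2R}{\pi w}\int|g(p)|^2\,dp
\end{equation}
whenever $g$ is continuous off $0$ and $(1+|p|)\,g(p)$ is bounded. Define
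\begin{gather*}
\check g(\xi)=\frac1{2\pi w}\int g(p)\,e^{ip\xi/w}\,dp\,,\\
\bK_g(x,y)=\frac1L\Big(\bar u(x)u(y)\,\check g\big(\tfrac{x-y}L\big)
+u(x)\bar u(y)\,\check g\big(\tfrac{y-x}L\big)\Big)\,.
\end{gather*}

\begin{lemma}\label{l3}
If $g$ is bounded, continuous off $0$, and decays exponentially, then
$\|\one_R\,(g(\bH)-\bK_g)\,\one_R\|_2\to0$.
\end{lemma}

\begin{proof}
For $g_0(p)=(p-z)^{-1}$ with $\Im z>0$ we have
$\check g_0(\xi)=\frac iwe^{iz\xi/w}\,\one_{\xi>0}$. The conclusion for $g_0$ is
then \eqref{res}; the diagonal is negligible because
$\max_{|x|\le RL}|u(x)|^2=o(L)$. By conjugation and linearity, it holds for all
$g_0$ in the span of the functions $(p-z)^{-1}$, $z\notin\R$. This span is dense
in $L^2(\R)$.

Put $g_1=g-g_0$. The function $\check g_1$ is bounded and continuous off $0$, so
\eqref{mean} and Plancherel's identity give
$\limsup\|\one_R\bK_{g_1}\one_R\|_2\le C\|g_1\|_{L^2}$. By \eqref{trace}, the
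same bound holds for $\one_R\,g_1(\bH)\,\one_R$. It remains to let $g_0$ tend to
$g$ in $L^2$.
\end{proof}

\subsubsection{}

Let $t_j=\lfloor L\tau_j\rfloor$, where $\tau_1<\dots<\tau_m$. For $i\ne j$ we
have $K_{ij}=g_L(\bH)$, where $g_L(p)$ is $(1+p/(LE))^{t_i-t_j}$ multiplied by
$\one_{p>0}$ if $i<j$, and by $-\one_{p\le0}$ if $i>j$. Let $g$ be the same
function with the power replaced by $e^{(\tau_i-\tau_j)p/E}$. On the spectrum of
$\bH$, where $-LE\le p\le L\|H\|$, the functions $g_L$ have a common exponential
bound for large $L$. Hence $(1+|p|)\,|g_L-g|\to0$ uniformly there, and by
\eqref{trace} we may replace $g_L$ by $g$. In both cases
$$
\check g(\xi)=-\frac1{2\pi}\,\frac1{v(\tau_i-\tau_j)+i\xi}\,.
$$
Writing $\zeta_j=v\tau_j+ix_j/L$, we conclude from Lemma \ref{l3} that
\begin{equation}\label{Kas}
K_{ij}(x_i,x_j)\approx-\frac1{2\pi L}
\left(\frac{\bar u(x_i)\,u(x_j)}{\zeta_i-\zeta_j}
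+\frac{u(x_i)\,\bar u(x_j)}{\bar\zeta_i-\bar\zeta_j}\right).
\end{equation}
This means that, on $|x_i|,|x_j|\le RL$, both sides are bounded in the
Hilbert--Schmidt norm and their difference tends to zero in this norm.

\subsubsection{}

Suppose first that $\int\phi(\tau,\xi)\,d\xi=0$ for every $\tau$. Then
$f(\tau,\xi)=\int_\xi^\infty\phi(\tau,\xi')\,d\xi'$ has compact support and, up
to centering,
$$
h_L(\phi)=\int\eta_{\lfloor L\tau\rfloor}(F^\tau)\,d\tau\,,\qquad
F^\tau(x)=f(\tau,x/L)\,.
$$
So the $m$th cumulant of $h_L(\phi)$, $m\ge2$, is the integral of \eqref{cum}
over $\tau_1,\dots,\tau_m$.

For distinct $\tau_j$, substitute \eqref{Kas} into \eqref{cum} and expand. A
term which uses both summands of \eqref{Kas} contains a factor $u(x_j)^2$ for
some $j$, and tends to zero by \eqref{mean}. The other two terms contain only
the factors $|u(x_j)|^2$. Therefore \eqref{cum} tends to
\begin{equation}\label{lim}
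-\frac2{(2\pi)^m}\,\Re\int\sum_\sigma\prod_{j=1}^m
\frac{f(\tau_j,\xi_j)\,d\xi_j}{\zeta_j-\zeta_{\sigma(j)}}\,,
\qquad\zeta_j=v\tau_j+i\xi_j\,.
\end{equation}
For $m\ge3$ the sum over $\sigma$ is zero. Indeed, inserting $m$ between
consecutive elements $k,l$ of an $(m-1)$-cycle multiplies its weight by
$$
\frac1{\zeta_k-\zeta_m}-\frac1{\zeta_l-\zeta_m}\,,
$$
and these differences add up to zero around the cycle. For $m=2$, two
integrations by parts turn \eqref{lim} into
$$
-\frac1{2\pi^2}\iint\phi(\tau_1,\xi_1)\,\phi(\tau_2,\xi_2)\,
\log|\zeta_1-\zeta_2|\,d\xi_1\,d\xi_2\,.
$$

\subsubsection{}

To integrate over the times we need a uniform bound. Since $D\ge E_+-E\ge0$,
$$
1\le\frac{1+L^2D^2}{1+L^2(E_+-E)^2}\,,
$$
and hence
$$
\|QFP\|_2^2\le\|F\,(\bH-i)^{-1}\|_2^2+\|L\,[F,H]\,(\bH-i)^{-1}\|_2^2\,.
$$
For $F=F^\tau$, the operators $F$ and $L[F,H]$ are uniformly bounded and are
supported in $|x|\le RL$ for some $R$. By \eqref{trace}, the right-hand side is
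bounded, uniformly in $\tau$, and so is \eqref{cumb}. By dominated convergence,
the cumulants of $h_L(\phi)$ converge to those of a centered Gaussian variable
with variance $\mathcal C(\phi,\phi)$, where
\begin{equation}\label{cov}
\mathcal C(\phi,\phi')=-\frac1{2\pi^2}\int_{\R^4}\phi(\tau,\xi)\,
\phi'(\tau',\xi')\,\log\big|v(\tau-\tau')+i(\xi-\xi')\big|\,.
\end{equation}

\subsubsection{}\label{split}

For general $\phi$, put $m(\tau)=\int\phi(\tau,\xi)\,d\xi$, so that $\int m=0$.
Choose a smooth probability density $\beta$ supported in $[-1,1]$, and let
$$
\phi_R(\tau,\xi)=m(\tau)\,R^{-1}\beta(\xi/R)\,,\qquad R\ge1\,.
$$
The preceding argument applies to $\phi-\phi_R$. The Fourier transform shows that
$\mathcal C(\phi_R,\phi_R)=O(1/R)$. It thus suffices to prove that
\begin{equation}\label{tail}
\limsup_{L\to\infty}\Var h_L(\phi_R)\le CR^{-1/2}\,.
\end{equation}

Apply Lemma \ref{l2}. Here $Y=Q[F,H]P$ with $F(x)=\int_{x/(RL)}^\infty\beta$. The
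operator $L[F,H]$ has norm at most $C/R$ and is supported in $|x|\le2RL$. By
\eqref{Sb}, for $0<\delta\le1$,
$$
\frac{S_m(q)}{D^2}\le\frac{CL}{D}\,\one_{LD\le\delta}
+\frac C\delta\,\frac{L^2}{1+L^2(E_+-E)^2}\,.
$$
By \eqref{dyad}, the first term contributes at most $C\delta$. The second
contributes at most $C\delta^{-1}R^{-2}\,\|\one_{2R}(\bH-i)^{-1}\|_2^2$, whose
limit is $O(1/(\delta R))$ by \eqref{trace}. The choice $\delta=R^{-1/2}$ gives
\eqref{tail}.

\subsubsection{}

Finally, fix a column $x$. By \eqref{res} and Section \ref{herg}, for
$y,y'\in\{x,x+1\}$,
$$
L\,\mu_{y,y'}(E+dp/L)\to\frac1{\pi w}\,\Re\big(u(y)\bar u(y')\big)\,dp
$$
vaguely. So the measure \eqref{nu}, rescaled in the same way in both variables,
converges to Lebesgue measure multiplied by
$$
\frac{2c_x^2}{\pi^2w^2}\,\Big(\Im\big(u(x+1)\bar u(x)\big)\Big)^2=\frac1{2\pi^2}\,.
$$
The region $\{E_-\le E<E_+,\ D\le\ep\}$ is a triangle of area $\ep^2/2$. Hence
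$\nu_x(D\le\ep)\sim\ep^2/(4\pi^2)$ as $\ep\to0$. We insert this into \eqref{col}
and integrate by parts. This completes the proof of the following result.

\begin{theorem}\label{t1}
Let $E>0$ be a regular level of an arbitrary medium. Then the variables
$h_L(\phi)$ converge jointly in distribution, as $L\to\infty$, to the Gaussian
free field with covariance \eqref{cov}. Moreover, for every $x$,
$$
\Var\big(h(t,x)-h(0,x)\big)\sim\frac1{\pi^2}\,\log t\,,\qquad t\to\infty\,.
$$
\end{theorem}

\subsection{Ergodic media}

\subsubsection{}

From now until Section \ref{secArb}, the sequence $(a_x,b_x)$ is stationary and
ergodic. Let $\gamma$ be the Lyapunov exponent of $H$ and $N$ its integrated
density of states. The density of the paths is
$$
\rho=\EE\,P(0,0)=1-N(E)\,.
$$

We first check that almost every $E$ with $\gamma(E)=0$ is almost surely regular.
This is the two-sided form of \cite[Theorem 4]{ALS}. By Section \ref{kot}, for
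almost every such $E$ the Weyl functions have boundary values $m_x=m_x(E+i0)$
with $\Im m_x>0$ and $\EE(1/\Im m_x)<\infty$. The formula
$f(x+1)/f(x)=-m_x/c_x$ defines a complex solution of $Hf=Ef$. Its current
$-|f(x)|^2\,\Im m_x$ is a nonzero constant. Thus $\Re f$ and $\Im f$ are a basis
of solutions, and we may normalize $|f(x)|^2=1/\Im m_x$.

Multiply $f$ by an independent uniformly distributed phase. Since $|f(x)|$ and
$f(x+1)/f(x)$ are stationary functions of the medium, the result is a stationary
square integrable sequence. By Birkhoff's theorem, the forward and backward
averages of $|f|^2$ converge almost surely to a common finite limit, and so do
those of $f^2$. This property does not depend on the phase, and it says that $E$
is regular.

By \eqref{res}, $\Im G(x,x;E+i0)=|u(x)|^2/w$. Averaging over $x$, we see that the
velocity is nonrandom:
\begin{equation}\label{vel}
v^{-1}=E\cdot\EE\,\Im G(0,0;E+i0)\,.
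\end{equation}

\subsubsection{}

Now let $\gamma(E)>0$. By Oseledets' theorem, almost surely $H\psi=E\psi$ has two
solutions $\psi_\pm$, where $\psi_\pm$ decays exponentially at $\pm\infty$ and
grows exponentially at the other end. So $E$ is not an eigenvalue, and
\eqref{green} provides a solution of $(H-E)g=\delta_x$ in $\ell^2$. This means
that $(s-E)^{-2}$ is integrable with respect to $\mu_{x,x}(ds)$. Since
$D\ge E_+-E$ and
$$
\nu_x\le2c_x^2\big(\mu_{x,x}\otimes\mu_{x+1,x+1}+\mu_{x+1,x+1}\otimes\mu_{x,x}\big)\,,
$$
the stationary sequence
$$
\sigma_x=\|D^{-1}Y_x\|_2=\Big(\int D^{-2}\,d\nu_x\Big)^{1/2}
$$
is almost surely finite.

By \eqref{col}, $\Var(h(t,x)-h(s,x))\le2\sigma_x^2$. Since $D$ has no kernel,
$$
Q(\chi_y-\chi_x)P=D^{-1}Y_y-D^{-1}Y_x\,,
$$
and \eqref{var} gives $\Var(h(t,y)-h(t,x))\le(\sigma_x+\sigma_y)^2$. Together,
these yield
\begin{equation}\label{tight}
\Var\big(h(t,y)-h(s,x)\big)\le9\,(\sigma_x+\sigma_y)^2\,,
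\qquad s,t,x,y\in\Z\,.
\end{equation}

\subsubsection{}

Suppose in addition that $N'(E)$ exists and is finite, as it does for almost
every $E$. We show that the scaling limit is zero. Put
$$
s_L(x)^2=\int\min\Big(LD,\frac1{LD}\Big)\,\frac{d\nu_x}{D^2}\,.
$$
This is bounded by a constant, by \eqref{dyad}, and tends to zero almost surely,
since $\sigma_x<\infty$. Hence $\EE\,s_L(0)^2\to0$.

Split $\phi$ as in Section \ref{split}, with $R=1$. Lemma \ref{l2}, the bounds
\eqref{Sb}, and convexity give
$$
\EE\Var h_L(\phi_1)\le C\,\EE\,s_L(0)^2\to0\,.
$$
For $\phi-\phi_1$ we use \eqref{var} with $F_t=\sum_x\varphi(t,x)\chi_x$, where
$\varphi(t,x)=O(L^{-2})$ is the integral of $\phi-\phi_1$ over the corresponding
cell of mesh $1/L$. There are $O(L)$ nonzero functions $F_t$. Each is $O(1/L)$
and is supported in $|x|\le CL$.

Decompose $\cH$ according to whether $LD\le\delta$ or not, where $0<\delta<1$. On
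the first subspace $E_+\le E+\delta/L$, so its contribution to \eqref{var} is at
most
$$
C\sum_{|x|\le CL}\mu_{x,x}\big((E,E+\delta/L]\big)\,.
$$
The mean of this is at most $C'L\,(N(E+\delta/L)-N(E))\le C''\delta$. On the
second subspace $X_t=\sum_x\varphi(t,x)D^{-1}Y_x$. The square root of the
quadratic form \eqref{var} is a seminorm, so by the triangle inequality in $x$
and \eqref{Sb} the contribution is at most
$$
\frac C\delta\Big(\frac1L\sum_{|x|\le CL}s_L(x)\Big)^2\,,
$$
whose mean tends to zero. Letting $\delta\to0$, we arrive at our main result.

\begin{theorem}\label{t2}
Let the medium be stationary and ergodic, and let $E>0$.
\begin{enumerate}
\item[(i)] For Lebesgue almost every $E$ with $\gamma(E)=0$, the conclusions of
Theorem \ref{t1} hold for almost every medium, with the velocity \eqref{vel}.
\item[(ii)] For every $E$ with $\gamma(E)>0$, the bound \eqref{tight} holds almost
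surely, with a finite stationary sequence $\sigma_x$. For Lebesgue almost every
such $E$, also $\EE\Var h_L(\phi)\to0$ for all $\phi$.
\end{enumerate}
In particular, for almost every $E$, the height function converges to the free
field if and only if $\gamma(E)=0$.
\end{theorem}

\subsection{The Aubry--Andr\'e medium}\label{secAA}

\subsubsection{}

Let $\alpha$ be irrational and $\lambda\ge0$. Define the weights by \eqref{cf}
with
$$
c_x=1\,,\qquad d_x=3+2\lambda+2\lambda\cos2\pi(\theta+x\alpha)\,,
$$
that is,
\begin{equation}\label{AA}
a_x^2=b_x^{-2}=d_x-\cfrac1{d_{x-1}-\cfrac1{d_{x-2}-\cdots}}\,.
\end{equation}
These are continuous functions of $\theta+x\alpha$, so for uniform
$\theta\in\R/\Z$ the medium is ergodic. The matrix $H-3-2\lambda$ is the almost
Mathieu operator. We use two known facts, both valid for all irrational $\alpha$.
First, $\gamma(E)\ge\max(0,\log\lambda)$, with equality on the spectrum
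\cite{BJ}. Second, $N$ is absolutely continuous if $\lambda\ne1$ \cite{AD}.

Every density $\rho\in(0,1)$ equals $1-N(E)$ for some $E$ in the spectrum. An
absolutely continuous function maps null sets to null sets, so the exceptional
levels in Theorem \ref{t2} correspond to a null set of densities. This gives

\begin{corollary}\label{corAA}
Let $\alpha$ be any irrational number and let the weights be \eqref{AA}.
\begin{enumerate}
\item[(i)] If $\lambda<1$, then for almost every density and almost every $\theta$
the height function converges to the free field \eqref{cov}, and
$\Var(h(t,x)-h(0,x))\sim\pi^{-2}\log t$.
\item[(ii)] If $\lambda>1$, then for every density and almost every $\theta$ the
bound \eqref{tight} holds. For almost every density the scaling limit is zero.
\end{enumerate}
\end{corollary}

\begin{remark}
The word ``almost'' cannot be removed from the densities in (i). For
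$0<\lambda<1$ the spectrum is a Cantor set \cite{AJ}, and $\gamma>0$ in its gaps.
By Theorem \ref{t2}, the surface is smooth at a countable dense set of densities.
\end{remark}

\subsection{Arbitrary media}\label{secArb}

\subsubsection{}

We now drop all assumptions on the medium except boundedness. Along a column the
variance is $O(\log t)$, by \eqref{col} and \eqref{dyad}. Across the columns it
is $\|Q\chi P\|_2^2$, where $\chi$ is the indicator of an interval $\Lambda$ of
$L$ sites. We may assume $E\le\|H\|$. Put
$$
\ep=e^{-\sqrt L}\,,\qquad\delta=\ep/\sqrt L\,,\qquad
\Pi=\one_{[E-\delta,E+\delta]}(H)\,.
$$
By \eqref{dyad}, the region $D>\delta$ contributes $O(\sqrt L)$. The region
$D\le\delta$ contributes at most $\|\chi\Pi\|_2^2$.

Let $k$ be the number of eigenvalues of the truncation $H_\Lambda$ within $\ep$ of
$E$. We bound it by the argument of Craig and Simon \cite{CS}. The corner entry of
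$(H_\Lambda-E-i\ep)^{-1}$ is at most $1/\ep$ in absolute value, and up to sign it
is the product of the off-diagonal entries divided by the determinant. Therefore
$$
\ep\,\kappa^{-2L}\le|\det(H_\Lambda-E-i\ep)|\le\ep^k\,C^L\,,
$$
and $k=O(\sqrt L)$. Next,
$$
(H_\Lambda-E)\,\chi\Pi=\chi(H-E)\Pi-\chi H(1-\chi)\Pi\,.
$$
The first term has norm at most $\delta$ and the second has rank at most $2$.
Inverting $H_\Lambda-E$ away from its $k$ small eigenvalues, we find that at most
$k+2$ singular values of $\chi\Pi$ exceed $\delta/\ep$. All of them are at most
$1$, and at most $L$ are nonzero. So $\|\chi\Pi\|_2^2\le k+3=O(\sqrt L)$.

\subsubsection{}

The following medium attains this order. It imitates, with bounded weights, the
nested singlets which were produced in \cite{VRL} by rapidly decaying couplings.

Let $s(x)$, $x\ge1$, start from $s(1)=0$ and move by steps $\pm1$ through
consecutive blocks, the $j$th of which is $0\to j\to-j\to0$ and has length $4j$.
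Put
$$
z(x)=z(1-x)=e^{(-1)^xs(x)/2}\,,\quad x\ge1\,,
$$
and
$$
c_x=\frac1{z(x)z(x+1)}\,,\qquad d_x=E=5\,.
$$
Then $e^{-1/2}\le c_x\le e^{1/2}$, so Section \ref{conv} applies. For a solution
of $Hf=Ef$ the ratio $|f|/z$ is constant on each parity class, so $E$ is not an
eigenvalue. For $j\ge2$, the interior of the $j$th block contains an even site
$x_j$ and an odd site $x_j'$ at which $z^2\ge e^{j-1}$. The sum of $z^2$ over the
first $j$ blocks is at most $C_0e^j$.

\subsubsection{}

Since the diagonal of $H$ is constant, the half-line spectral measures are
symmetric about $E$, and the Weyl functions at $E+i\ep$ are purely imaginary.
Hence we can write $\psi_+(x)=(-i)^xz(x)\,y_x$ with $y_x>0$ and
$\max(y_0,y_1)=1$. The equation for $\psi_+$ becomes
$$
y_{x-1}-y_{x+1}=\ep\,z(x)^2\,y_x\,.
$$
It shows that $y_x\le1$ for $x\ge0$, and that over the first $j$ blocks $y$
decreases by at most $C_0\ep e^j$ in each parity class. So if
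$\ep\le e^{-j}/(2C_0)$, then $y\ge\oh$ at $x_j$ or at $x'_j$.

By symmetry, $\psi_-(x)=\psi_+(1-x)$, and \eqref{green} gives
$$
G(1-x,x;E+i\ep)=(-1)^{x+1}\,\frac{z(x)^2\,y_x^2}{y_0^2+y_1^2}\,,\qquad x\ge1\,.
$$
The sign does not depend on $\ep$. From
$$
P=\frac12+\frac1\pi\int_0^\infty\Re\,(H-E-i\ep)^{-1}\,d\ep
$$
we obtain
$$
|P(1-x_j,x_j)|+|P(1-x'_j,x'_j)|\ge
\frac1\pi\cdot\frac{e^{-j}}{2C_0}\cdot\frac{e^{j-1}}8\,,
$$
which is a positive constant. For $\Lambda=[1,L]$ we have
$$
\|Q\chi P\|_2^2=\sum_{x\in\Lambda,\ y\notin\Lambda}P(x,y)^2\,,
$$
and the number of blocks in $\Lambda$ is of order $\sqrt L$. We have proved

\begin{theorem}\label{t3}
In every medium, and for every Fermi level,
$$
\Var\big(h(t,x+L)-h(0,x)\big)\le C\big(\sqrt{|L|}+\log(2+|t|)\big)\,,
$$
where $C$ depends only on $\kappa$ and $E$. There exist a medium, a level $E$, and
$c>0$ such that $\Var(h(0,L)-h(0,0))\ge c\sqrt L$ for all large $L$.
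\end{theorem}

\appendix

\section{Summary of facts about Jacobi matrices}

A general reference for this material is \cite{T}.

\subsection{Weyl solutions}

For $\Im z>0$ the equation $H\psi=z\psi$ has solutions $\psi_\pm$, unique up to a
factor, which are square summable at $\pm\infty$. The matrix of $(H-z)^{-1}$ is
symmetric, and for $x\le y$
\begin{equation}\label{green}
G(x,y;z)=\frac{\psi_-(x)\,\psi_+(y)}
{c_0\big(\psi_-(0)\psi_+(1)-\psi_-(1)\psi_+(0)\big)}\,.
\end{equation}
The current of a solution,
\begin{equation}\label{cur}
j_x=c_x\,\Im\big(\psi(x+1)\,\bar\psi(x)\big)\,,
\end{equation}
satisfies $j_x-j_{x-1}=\Im z\,|\psi(x)|^2$. It is therefore negative for $\psi_+$
and positive for $\psi_-$. The Weyl function
$$
m_x(z)=-c_x\,\psi_+(x+1)/\psi_+(x)
$$
is $c_x^2$ times the first diagonal entry of the resolvent of $H$ truncated to
$[x+1,\infty)$. It has finite boundary values at almost every real point.

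\subsection{Convergence of measures}\label{herg}

Let $\mu_L$ be positive measures on $\R$ such that $\int(p-z)^{-1}d\mu_L(p)$ tends
to a constant $c$ for all $z$ with $\Im z>0$. Then $(1+p^2)^{-1}d\mu_L$ converges
weakly to $\pi^{-1}\Im c\,(1+p^2)^{-1}dp$. Off-diagonal spectral measures are
reduced to positive ones by polarization.

\subsection{Kotani's estimate}\label{kot}

In the ergodic case, $N(E)=\EE\,\mu_{0,0}((-\infty,E])$ is continuous, and
$\gamma(z)$ is the almost sure exponential growth rate of the transfer matrices of
$H\psi=z\psi$. They are related by the Thouless formula
$$
\gamma(z)=\int\log|z-s|\,dN(s)-\EE\log c_0\,.
$$
For $z=E+i\ep$ one has $\gamma(z)=\EE\log|\psi_+(0)/\psi_+(1)|$, and the identity
for the current reads
$$
\Im m_{x-1}\,|\psi_+(x-1)|^2=(\Im m_x+\ep)\,|\psi_+(x)|^2\,.
$$
Taking logarithms and averaging gives
$$
2\gamma(E+i\ep)=\EE\log\Big(1+\frac\ep{\Im m_0}\Big)\ge\EE\,\frac\ep{\Im m_0+\ep}\,.
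$$
If $\gamma(E)=0$ and $N'(E)$ exists and is finite, then
$\gamma(E+i\ep)/\ep\to\pi N'(E)$ by the Thouless formula. Fatou's lemma and
Fubini's theorem now give the estimate of \cite{Ko}:
$$
\EE\,\frac1{\Im m_0(E+i0)}\le2\pi N'(E)<\infty
$$
for almost every $E$ with $\gamma(E)=0$.

\end{document}
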